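\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\step}[1]{\paragraph{\textmd{\textit{#1}}}}

\title{On the existence of entropy solutions with vacuum for gas dynamics without power-like behavior of the pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
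We study the one-dimensional Euler equations for a barotropic gas, with large bounded data that may contain vacuum. The known global existence theorems require the pressure to be exactly linear, or to have a leading term $\kappa\rho^\gamma$ with $\gamma>1$ at vacuum. We prove that no leading term is needed. Global entropy solutions exist for every genuinely nonlinear pressure such that $p'\gtrsim\rho^2$ and $\rho|p''|+\rho^2|p'''|\lesssim p'$ near vacuum. This includes isothermal flows of real gases, logarithmic corrections, and laws whose local adiabatic exponent has no limit.

We treat the entropy equation as a wave equation with a monotone degenerate speed. Monotonicity gives estimates that do not depend on how the speed vanishes, and these replace the expansions of the entropy kernel in the reduction of Young measures.

\vspace{2ex}
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):}
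Primary 35L65; Secondary 35L80, 35Q31, 76N10.
\end{abstract}

\section{Introduction}

The subject of this paper is the system
\begin{equation}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p(\rho))_x=0,
\label{euler}
\end{equation}
where $t>0$, $x\in\re$, and $\rho\geq0$, $u$, $p(\rho)$ are the density, the velocity, and the pressure of a gas. We write it as $U_t+\Fl(U)_x=0$ with $U=(\rho,\rho u)$. For $\rho>0$ we assume strict hyperbolicity and genuine nonlinearity:
\begin{equation}
p'(\rho)>0,\qquad 2p'(\rho)+\rho p''(\rho)>0.
\label{gnl}
\end{equation}

For large bounded data, global solutions are constructed by compensated compactness~\cite{Tartar,DiPerna1}. Approximate solutions generate probability measures $\nu$ on the state space that satisfy Tartar's relation
\begin{equation}
\langle\nu,\eta\tilde q-\tilde\eta q\rangle=
\langle\nu,\eta\rangle\langle\nu,\tilde q\rangle-\langle\nu,\tilde\eta\rangle\langle\nu,q\rangle
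\label{tartar}
\end{equation}
for suitable entropy pairs $(\eta,q)$ and $(\tilde\eta,\tilde q)$, and one has to deduce that $\nu$ is a Dirac mass. When vacuum is allowed, \eqref{tartar} is available only for \emph{weak} entropies, which vanish at $\rho=0$. For this reason the theory has depended on the precise behavior of $p$ at the origin.

\step{Reduction to a degenerate wave equation}

Set $v:=1/\rho$ and $c:=\rho\sqrt{p'(\rho)}$. A function $\eta=\rho F$ is an entropy if and only if
\begin{equation}
F_{vv}-c^2F_{uu}=0.
\label{wave}
\end{equation}
This is a wave equation in which $v$ plays the role of time. Its speed $c$ depends on time only, and tends to $0$ at vacuum. The second condition in \eqref{gnl} says that this speed is monotone.

\step{The power-like case}

For $p=\kappa\rho^\gamma$, global existence was proved by DiPerna~\cite{DiPerna2} for a sequence of exponents, by Ding, Chen and Luo~\cite{DCL,Chen} for $1<\gamma\leq5/3$, by Lions, Perthame and Tadmor~\cite{LPT} for $\gamma\geq3$, and by Lions, Perthame and Souganidis~\cite{LPS} for $1<\gamma<3$. Here the kernel that generates the weak entropies is explicit.

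The results closest to ours are due to Chen and LeFloch~\cite{CL1,CL2}. They treat pressures that equal $\kappa\rho^\gamma$ near vacuum up to suitable higher-order terms, with $1<\gamma<3$. Their proofs expand the kernel by means of Bessel functions and identify its singularities. The extensions to finite energy data in~\cite{SS,CHLWW} also assume a leading power at vacuum.

\step{The isothermal case}

For $p=\kappa\rho$, data of bounded variation without vacuum were treated by Nishida~\cite{Nishida}. Bounded data with vacuum were treated by Huang and Wang~\cite{HW} and by LeFloch and Shelukhin~\cite{LS}, again through explicit entropies.

To our knowledge, existence for large bounded data with vacuum has remained open outside these classes, even for $p=\rho+\rho^2$ or $p=\rho^{5/3}|\log\rho|$ near the origin. The first example is typical of real gases at constant temperature.

\step{Our results}

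We prove that $\nu$ is a Dirac mass (Theorem~\ref{thm:dirac}) and that global entropy solutions exist (Theorem~\ref{thm:exist}) under \eqref{gnl} and one integral inequality. The inequality holds whenever $p'\gtrsim\rho^2$ and $\rho|p''|+\rho^2|p'''|\lesssim p'$. A single proof thus covers the powers with $0<\gamma\leq3$, the perturbations of~\cite{CL1,CL2}, the two examples above, and pressures with no asymptotic behavior at all. It does not cover pressures that vanish faster than $\rho^3$ (see Remark~\ref{rmk:range}).

\step{Overview of the technique}

The starting point is the work of Ghisi, Gobbino and Reissig~\cite{GGR} on linear wave equations with a degenerate time-dependent speed. They show that monotonicity alone limits the derivative loss, however fast the speed vanishes. They also split time at frequency-dependent points, and use derivatives of the coefficient only away from the degeneracy, through a correction of the type introduced by Tarama~\cite{Tarama}.

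We apply this principle to \eqref{wave}. Monotonicity bounds weak entropies uniformly up to vacuum. Away from vacuum, a Tarama-type correction shows that on high-frequency packets the left-hand side of \eqref{tartar} has a definite sign, up to small errors. Since the right-hand side is a form of rank at most two, the distributions of the Riemann invariants under $\nu$ must be singular. Singularity provides new test functions near one corner of the support, and these force $\nu$ to be a Dirac mass.

Several ingredients have earlier sources. Exponential entropies that concentrate on the edges of the support come from~\cite{DiPerna1}, and entropies that vanish on one side of a characteristic come from~\cite{Serre}. The passage from convex exponential entropies to further entropies appears in~\cite{HW}. The approximate flux is that of Lu~\cite{Lu}. The Riccati equation and the harmonic majorant in Proposition~\ref{prop:ode} are standard devices of Weyl--Titchmarsh theory.

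\step{Structure of the paper}

Section~\ref{sec:statements} contains the statements and some examples. Section~\ref{sec:estimates} develops the linear estimates for the entropy equation. The results on \eqref{euler} are proved in Section~\ref{sec:proofs}.

\section{Statements and examples}\label{sec:statements}

\subsection{Assumptions and notion of solution}

We fix $\rho_*>0$ and $u_*\in\re$, and we assume that
\begin{equation}
p\in C^0([0,\rho_*])\cap C^3((0,\rho_*]),\qquad p(0)=0,\qquad
\text{\eqref{gnl} holds in }(0,\rho_*].
\label{H1}
\end{equation}
Let $k(\rho)$ be a primitive of $\sqrt{p'(\rho)}/\rho$. We set $k_*:=k(\rho_*)$ and $k_0:=k(0^+)$, where $k_0=-\infty$ is allowed. The Riemann invariants are $w:=u+k$ and $z:=u-k$. We also set
\[
c:=\rho\sqrt{p'},\qquad
a:=\frac1{2c}\frac{dc}{dk}=\frac{2p'+\rho p''}{4(p')^{3/2}}>0.
\]
Our second assumption is that, for some constant $L$,
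\begin{equation}
\int_{k(\rho)}^{k_*}\left(\left|\frac{da}{dk}\right|+a^2\right)dk\leq\frac L\rho
\qquad\forall\rho\in(0,\rho_*].
\label{H2}
\end{equation}

Assumption \eqref{H1} implies that
\begin{equation}
c(\rho)\to0\qquad\text{and}\qquad\rho\,k(\rho)^2\to0\qquad\text{as }\rho\to0^+.
\label{limits}
\end{equation}
The first limit holds because $c$ is increasing and $c^2/\rho^2=p'$ is integrable. For the second one, the Cauchy--Schwarz inequality gives $\rho\,|k(\rho_1)-k(\rho)|^2\leq p(\rho_1)$ for $\rho<\rho_1$, and $p(\rho_1)$ is arbitrarily small.

We work in the region
\[
\Sigma:=\left\{(\rho,\rho u):\ 0<\rho\leq\rho_*,\ |u-u_*|\leq k_*-k(\rho)\right\}.
\]
By \eqref{limits}, its closure is the compact set $\overline\Sigma=\Sigma\cup\{(0,0)\}$. It is convex because $(\rho k)''=\rho^{-1}dc/d\rho>0$.

An \emph{entropy pair} is a pair $(\eta,q)\in C^2(\Sigma)\times C^1(\Sigma)$ with $\nabla q=\nabla\eta\,\nabla\Fl$. It is \emph{convex} if $\eta$ is a convex function of $U$. It is \emph{weak} if
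\begin{equation}
(1+|k|)\,|\eta|+|q|\to0\qquad\text{as $\rho\to0^+$, uniformly in }\Sigma,
\label{weak}
\end{equation}
and in this case we extend it by $0$ at vacuum. For finite $k_0$ this is the usual notion.

An \emph{entropy solution} with datum $U_0$ is a measurable map $U:(0,+\infty)\times\re\to\overline\Sigma$ such that
\begin{equation}
\iint\left(\eta(U)\phi_t+q(U)\phi_x\right)dx\,dt+\int\eta(U_0)\phi(0,x)\,dx\geq0
\label{entropy}
\end{equation}
for every convex weak pair and every nonnegative $\phi\in C^\infty_c(\re^2)$. By \eqref{limits}, the pairs $\pm(\rho,\rho u)$ and $\pm(\rho u,\rho u^2+p)$ are weak, so entropy solutions are weak solutions of \eqref{euler}. If $p'$ is bounded, the mechanical energy also gives a convex weak pair.

\subsection{Compactness and global existence}

\begin{thm}[Reduction of Young measures]\label{thm:dirac}
Assume \eqref{H1} and \eqref{H2}. Then there exists a countable family of convex weak entropy pairs with the following property. Every probability measure $\nu$ on $\overline\Sigma$ that satisfies \eqref{tartar} for all pairs in the family is a Dirac mass.
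\end{thm}

\begin{thm}[Global existence with vacuum]\label{thm:exist}
Assume \eqref{H1} and \eqref{H2}. Then the following statements hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item \emph{(Existence).} Every measurable $U_0:\re\to\overline\Sigma$ is the datum of an entropy solution.
\item \emph{(Compactness).} Every sequence of entropy solutions has a subsequence that converges in $L^1_{\mathrm{loc}}((0,+\infty)\times\re)$.
\end{enumerate}
\end{thm}

\begin{cor}[A pointwise condition]\label{cor:point}
Assume \eqref{H1}, and assume that for some constant $C$
\begin{equation}
\rho^2\leq Cp'(\rho),\qquad \rho|p''(\rho)|+\rho^2|p'''(\rho)|\leq Cp'(\rho)
\qquad\forall\rho\in(0,\rho_*].
\label{point}
\end{equation}
Then \eqref{H2} holds, and hence Theorems~\ref{thm:dirac} and~\ref{thm:exist} apply.
\end{cor}

\begin{rmk}[Size of the data]
Conditions \eqref{H2} and \eqref{point} restrict $p$ only near the origin. Suppose that \eqref{H1} holds on each compact subinterval of an interval $[0,\rho_{\max})$ on which $k$ is unbounded from above. Then every datum with bounded velocity and $\sup\rho_0<\rho_{\max}$ takes values in some region $\overline\Sigma$.
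\end{rmk}

\begin{rmk}[The range that is not covered]\label{rmk:range}
Assumption \eqref{H2} implies $\rho^2\leq Cp'$, by \eqref{soft} below. Pure powers with $\gamma>3$ are covered by~\cite{LPT}. We do not know whether Theorem~\ref{thm:dirac} is true under \eqref{H1} alone.
\end{rmk}

\begin{ex}[Real gases at constant temperature]
Condition \eqref{point} holds if $p\in C^3([0,\rho_*])$ and $p'>0$ in $[0,\rho_*]$. This covers $p=\rho+\rho^2$. It also covers the van der Waals isotherms
\[
p(\rho)=\frac{RT\rho}{1-b\rho}-A\rho^2,\qquad RT>\frac{81A}{256\,b},
\]
which satisfy \eqref{gnl} in the whole interval $(0,1/b)$.
\end{ex}

\begin{ex}[Logarithmic corrections]
Condition \eqref{point} holds near the origin for $p=\rho^\gamma|\log\rho|^\sigma$, with $0<\gamma<3$ and $\sigma\in\re$. For $\gamma=1$ the value $k_0$ is finite exactly when $\sigma<-2$, so this family crosses the border between polytropic and isothermal behavior.
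\end{ex}

\begin{ex}[Oscillating adiabatic exponent]
Let $\gamma:\re\to[1,3]$ be any $C^1$ function with bounded derivative, and define $p$ by $p(0)=0$, $p'(1)=1$ and
\[
1+\frac{\rho p''(\rho)}{p'(\rho)}=\gamma(\log\rho).
\]
Then \eqref{H1} and \eqref{point} hold for every $\rho_*$. The gas may alternate between isothermal and cubic behavior infinitely many times as $\rho\to0^+$.
\end{ex}

\section{General entropy estimates}\label{sec:estimates}

We now regard $\rho$, $c$, $a$ as functions of $k$. A prime on a function of $k$ denotes the derivative in $k$, while $p'$ keeps its meaning. We set $k^*:=k_*+1$, and we extend $a$ to a nonnegative $C^1$ function on $(k_0,k^*]$ with $a(k^*)=0$. After enlarging $L$, for $k\leq k_*$ we have
\begin{equation}
a(k)\leq\Theta(k):=\int_k^{k^*}\left(|a'|+a^2\right)d\kappa\leq\frac L\rho,
\qquad\qquad
\frac{d\rho}{dk}=\frac{\rho^2}{c}\leq L.
\label{soft}
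\end{equation}
The second bound follows from the first by integrating $d(1/c)/d\rho=-2a/\rho^2$.

Write $\eta=\rho F$ and $q=u\eta+H$. Smooth solutions of \eqref{euler} satisfy $\eta_t+(u\eta)_x=-cF_ku_x-cF_uk_x$. Hence $(\eta,q)$ is an entropy pair if and only if
\begin{equation}
H_u=cF_k,\qquad H_k=cF_u.
\label{FH}
\end{equation}
With the substitution
\begin{equation}
F=c^{-1/2}(f_++f_-),\qquad H=c^{1/2}(f_+-f_-),
\label{subst}
\end{equation}
these equations become
\begin{equation}
(\partial_k-\partial_u)f_+=af_-,\qquad(\partial_k+\partial_u)f_-=af_+.
\label{system}
\end{equation}
System \eqref{system} is invariant under the \emph{reflection} that changes $u$ into $-u$ and exchanges $f_+$ with $f_-$. The reflection changes $w$ into $-z$.

A pair $(f_+,f_-)=e^{\xi w}(\alpha(k),\beta(k))$ solves \eqref{system} if and only if
\begin{equation}
\alpha'=a\beta,\qquad\beta'=a\alpha-2\xi\beta.
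\label{ode}
\end{equation}
Our first estimate uses only the sign of $a$, that is, the monotonicity of $c$. It plays the role of~\cite[Theorem~2.1]{GGR}.

\begin{prop}[Estimates due to monotonicity]\label{prop:ode}
There exists a solution $(\alpha,\beta)(k,\xi)$ of \eqref{ode}, continuous in $(k_0,k^*]\times\{\Rea\xi>0\}$ and holomorphic in $\xi$, with $\alpha(k^*,\xi)=1$ and the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item \emph{(Real parameter).} If $\xi>0$, then $0<\beta<\alpha\leq1$. As $\xi\to+\infty$, we have $\alpha\to1$ and $\xi\beta\to a/2$ locally uniformly in $k$.
\item \emph{(Complex parameter).} We have $|\beta|\leq|\alpha|\leq\exp\int_k^{k^*}a$. Moreover, for all $k$ and all $\zeta,b>0$,
\begin{equation}
|\alpha(k,\xi)|^2\leq\frac{2|\xi|}{\Rea\xi},
\qquad\quad
\frac1\pi\int_\re|\alpha(k,\zeta+i\tau)|^2\frac{b\,d\tau}{b^2+\tau^2}\leq1.
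\label{uniform}
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The ratio $r=\beta/\alpha$ has to solve $r'=a(1-r^2)-2\xi r$. Solutions of this equation satisfy
\[
(|r|^2)'=2a\,(1-|r|^2)\Rea r-4|r|^2\Rea\xi
\]
and
\begin{equation}
r(k)=e^{-2\xi(k-k_1)}r(k_1)+\int_{k_1}^ke^{-2\xi(k-\kappa)}a\,(1-r^2)\,d\kappa.
\label{duhamel}
\end{equation}
Take $k_j\downarrow k_0$, and let $r_j$ be the solution with $r_j(k_j)=0$. The first identity shows that $r_j$ exists on $[k_j,k^*]$ with $|r_j|<1$. The second shows that $r_j\geq0$ for real $\xi$. By the theorems of Montel and Arzel\`a--Ascoli, a subsequence converges locally uniformly to a solution $r$, holomorphic in $\xi$, with $|r|\leq1$. We set
\[
\alpha:=\exp\left(-\int_k^{k^*}ar\,d\kappa\right),\qquad\beta:=r\alpha.
\]

For real $\xi$ we have $0\leq r\leq1$. At a point where $r=1$ we would have $r'<0$, hence $r>1$ on its left. Thus $r<1$, and then $r>0$ by \eqref{duhamel}. As $\xi\to+\infty$, formula \eqref{duhamel} gives first $r=O(1/\xi)$ and then $\xi r\to a/2$, locally uniformly. This proves (i) and the first claim in (ii).

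For \eqref{uniform}, let $(\tilde\alpha,\tilde\beta)$ be the solution of \eqref{ode} equal to $(0,1)$ at $k^*$. The function $J:=|\tilde\beta|^2-|\tilde\alpha|^2$ satisfies $J'=-4|\tilde\beta|^2\Rea\xi\leq-4J\Rea\xi$. The Wronskian $\alpha\tilde\beta-\beta\tilde\alpha$ equals $e^{2\xi(k^*-k)}$. Therefore
\[
J\geq e^{4(k^*-k)\Rea\xi}=|\alpha\tilde\beta-\beta\tilde\alpha|^2.
\]
In particular $\tilde\beta\neq0$, and $\tilde r:=\tilde\alpha/\tilde\beta$ satisfies $|\tilde r|<1$. Dividing by $|\tilde\beta|^2$ we find
\[
|\alpha|^2\leq\frac{1-|\tilde r|^2}{|1-r\tilde r|^2}\leq\frac{1-|r\tilde r|^2}{|1-r\tilde r|^2}
=\Rea\frac{1+r\tilde r}{1-r\tilde r}=:P(\xi).
\]
For fixed $k$, the function $P$ is positive and harmonic in the right half-plane. For real $\xi$ we have $\tilde\beta>0$ and $\tilde\alpha=-\int_k^{k^*}a\tilde\beta\leq0$. Hence $r\tilde r\leq0$, and $P\leq1$ on the positive real axis.

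Harnack's inequality gives $P(\xi)\leq2|\xi|P(|\xi|)/\Rea\xi$. The Herglotz representation shows that the Poisson integral of $P(\zeta+i\,\cdot)$ at the point $\zeta+b$ is at most $P(\zeta+b)$. These two facts prove \eqref{uniform}.
\end{proof}

For an integer $n\geq1$, let $(\eta_n,q_n)$ and $(\eta_{-n},q_{-n})$ be the entropy pairs associated with
\begin{equation}
e^{nw}(\alpha,\beta)(k,n)\qquad\text{and}\qquad e^{-nz}(\beta,\alpha)(k,n).
\label{expo}
\end{equation}
We also set $(\eta_0,q_0):=(\rho,\rho u)$. This is the family of Theorem~\ref{thm:dirac}. To see that these pairs are weak, we glue a Kowalevskian bound and a hyperbolic bound at a point that depends on $n$.

\begin{prop}[Exponential entropies]\label{prop:expo}
For $n\neq0$ the pair $(\eta_n,q_n)$ is weak, and $\nabla^2\eta_n$ is positive definite in $\Sigma$.
\end{prop}

\begin{proof}
By reflection we can assume $n\geq1$. We have $F=e^{nw}\Phi$ with $\Phi:=c^{-1/2}(\alpha+\beta)$, and
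\[
\Phi\leq2c^{-1/2},\qquad\Phi'=-2nc^{-1/2}\beta\geq-n\Phi.
\]
Given $\rho$, let $\rho_n$ be the smallest density in $[\rho,\rho_*]$ at which $2n\sqrt{p'}\geq1$, or $\rho_n:=\rho_*$ if there is none. Then $n(k(\rho_n)-k(\rho))\leq\frac12\log(\rho_n/\rho)$. We use the second inequality between $\rho$ and $\rho_n$, and the first one at $\rho_n$. This gives
\[
\rho^{1/2}\Phi(k(\rho))\leq\rho_n^{1/2}\Phi(k(\rho_n))\leq2p'(\rho_n)^{-1/4}\leq C_n.
\]
Since $w$ is bounded from above in $\Sigma$, we obtain $\eta_n\leq C_n\rho^{1/2}$ and $|H|\leq C_nc^{1/2}$, with a new constant. Now \eqref{weak} follows from \eqref{limits}.

As a quadratic form, the Hessian of $\rho F$ in the variables $(\rho,\rho u)$ equals $\rho$ times the Hessian of $F$ in the variables $(v,u)$. By \eqref{FH} we have $F_{vv}=c^2F_{uu}$ and $F_{uv}=-H_{uu}$. Since $dk=-c\,dv$, we conclude that
\[
\nabla^2\eta_n(dU,dU)=n^2\rho\,c^{-1/2}e^{nw}\left(\alpha\,dw^2+\beta\,dz^2\right).\qedhere
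\]
\end{proof}

Next we superpose exponentials. In the rest of this section we use the coordinates $(w,k)$, and norms are taken in the variable $w$. By \eqref{uniform}, the functions $\xi^{-2}\alpha$ and $\xi^{-2}\beta$ are the Laplace transforms of real continuous functions $G_+(k,t)$ and $G_-(k,t)$ that vanish for $t\leq0$. For every $\zeta>0$ we have $|G_\pm|\leq C_\zeta e^{\zeta t}$, uniformly in $k$.

Let $\mathcal D$ be the space of smooth functions $h:\re\to\mathbb C$ that coincide near $-\infty$ with a finite linear combination of the functions $e^{nw}$, $n\geq1$. It contains $C^\infty_c(\re)$. The \emph{wave} $f=\W[h]$ with datum $h\in\mathcal D$ is defined by
\[
f_\pm(w,k):=\int_0^{+\infty}G_\pm(k,t)\,h''(w-t)\,dt.
\]
The map $\W$ commutes with translations and with complex conjugation, and $\W[e^{nw}]$ is the first pair in \eqref{expo}.

\begin{prop}[General estimates for waves]\label{prop:waves}
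Let $h\in\mathcal D$ and $f=\W[h]$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item \emph{(Approximation).} We have
\begin{equation}
|f_\pm(w,k)|\leq C\sup_{s\leq w}e^{w-s}|h''(s)|.
\label{sup}
\end{equation}
On every set $\{w\leq w_1\}$, the wave $f$ is a uniform limit of linear combinations of the waves $\W[e^{nw}]$.
\item \emph{(Estimate up to vacuum).} If $h\in C_c^\infty(\re)$, then for every $k$
\begin{equation}
\|f_\pm(\cdot,k)\|_{2}^2\leq\|h\|_1\|h'\|_1.
\label{L2}
\end{equation}
\item \emph{(Behavior near the front).} There exist real continuous functions $K_\pm(k,t)$, defined for $0\leq t<2(k-k_0)$ and independent of $h$, with $K_-(k,0)=a(k)/2$, $\partial_kK_+=aK_-$, and the following property. If $h$ vanishes in $(-\infty,s]$ and $0\leq w-s<2(k-k_0)$, then
\begin{equation}
f_+=h(w)+\int_0^{w-s}K_+(k,t)h(w-t)\,dt,\qquad
f_-=\int_0^{w-s}K_-(k,t)h(w-t)\,dt.
\label{front}
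\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Estimate \eqref{sup} follows from $|G_\pm|\leq Ce^{t/2}$. The function $e^{-w}h''$ is a continuous function of $e^w\in[0,e^{w_1}]$, hence a uniform limit of polynomials in $e^w$. This proves (i).

For (ii), the Laplace transforms of $f_\pm$ are $\alpha\hat h$ and $\beta\hat h$, where $\hat h(\xi):=\int e^{-\xi w}h\,dw$. Plancherel's identity and \eqref{uniform} give
\[
\|e^{-\zeta w}f_\pm\|_2^2\leq\frac1{2b}\sup_\tau\,(b^2+\tau^2)|\hat h(\zeta+i\tau)|^2
\leq\frac b2\|e^{-\zeta w}h\|_1^2+\frac1{2b}\|e^{-\zeta w}h'\|_1^2.
\]
We let $\zeta\to0^+$ and minimize over $b$.

For (iii), consider the identities
\begin{equation}
\begin{split}
f_+(w,k)&=h(w)-\int_k^{k^*}a(\kappa)f_-(w,\kappa)\,d\kappa,\\
f_-(w,k)&=f_-(w-2\theta,k-\theta)+\int_0^\theta a(k-\tau)f_+(w-2\tau,k-\tau)\,d\tau,
\end{split}
\label{integral}
\end{equation}
where $0\leq\theta<k-k_0$. They hold for exponentials by \eqref{ode}, and hence for all waves by (i). For $\theta=(w-s)/2$ the term $f_-(w-2\theta,k-\theta)$ vanishes by \eqref{sup}. Substituting the first identity into the second, we obtain a Volterra equation in $w$. Its coefficients are bounded on each region $\{2k-(w-s)\geq2k_1\}$ with $k_1>k_0$, so it has a unique continuous solution. For the same reason, the system
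\begin{align*}
K_+(k,t)&=-\int_k^{k^*}a(\kappa)K_-(\kappa,t)\,d\kappa,\\
K_-(k,t)&=\frac12a(k-t/2)+\int_0^{t/2}a(k-\tau)K_+(k-\tau,t-2\tau)\,d\tau
\end{align*}
has a unique continuous solution. By Fubini's theorem the right-hand sides of \eqref{front} solve the same Volterra problem as $f$, and hence they coincide with $f$.
\end{proof}

Behind the front, a wave contains a reflected part that depends on the behavior of $p$ at vacuum. We do not compute this part. We need only the following relation between its two components.

\begin{prop}[Estimate of Tarama type]\label{prop:tarama}
Let $\ell\in C^\infty_c((0,\delta))$, $E=\W[\ell]$ and $f=\W[\ell']$. Then $R:=f_++\frac a2E_-$ satisfies
\begin{equation}
\|R(\cdot,k)\|_{L^2(\delta,+\infty)}\leq\Theta(k)\left(\|\ell\|_1\|\ell'\|_1\right)^{1/2}.
\label{R1}
\end{equation}
Moreover, for every $k$ and every $\ep>0$ there exists $C(k,\ep)$, independent of $\ell$ and $\delta$, such that
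\begin{equation}
\|R(\cdot,k)\|_{L^2(\delta,+\infty)}\leq\ep\|\ell\|_2+C(k,\ep)\|\ell\|_1.
\label{R2}
\end{equation}
\end{prop}

\begin{proof}
For $\chi\in C^1([k,k^*])$, the second equation in \eqref{ode} gives
\begin{equation}
2\xi\int_k^{k^*}\chi\beta\,d\kappa=\int_k^{k^*}(\chi a\alpha+\chi'\beta)\,d\kappa-\big[\chi\beta\big]_k^{k^*}.
\label{parts}
\end{equation}
We choose $\chi=a$, and we recall that $\alpha=1-\int_k^{k^*}a\beta$ and $a(k^*)=0$. We obtain
\[
\xi\alpha+\frac a2\beta=\xi-\frac12\int_k^{k^*}(a^2\alpha+a'\beta)\,d\kappa.
\]
Multiplying by $\hat\ell$ and inverting the Laplace transform, we find
\[
R=\ell'-\frac12\int_k^{k^*}(a^2E_++a'E_-)\,d\kappa.
\]
Since $\ell'$ vanishes for $w>\delta$, estimate \eqref{R1} follows from \eqref{L2}.

For $w>\delta$ we can also replace $E_+$ by $E_+-\ell$. Thus $R$ agrees there with the function whose Laplace transform is $\mathcal R\hat\ell$, where
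\[
\mathcal R(\xi):=-\frac12\int_k^{k^*}\left(a^2(\alpha-1)+a'\beta\right)d\kappa.
\]
The functions $\alpha$ and $\beta$ are bounded on $[k,k^*]\times\{\Rea\xi>0\}$. Hence \eqref{parts} shows that $\alpha-1=O(1/|\xi|)$ there, and that $\int\chi\beta\to0$ as $|\xi|\to+\infty$. By density, the last limit holds also for the continuous function $\chi=a'$. So $\mathcal R$ is bounded, and tends to $0$ at infinity uniformly in the half-plane. Now \eqref{R2} follows from Plancherel's identity on $\Rea\xi=\zeta$ with $\zeta\to0^+$, if we use $|\hat\ell|\leq\|\ell\|_1$ on the bounded set where $|\mathcal R|>\ep$.
\end{proof}

We now combine these estimates. Fix two real functions $\varphi_1,\varphi_2\in C_c^\infty((0,1))$ with disjoint supports and unit $L^2$ norm. For $M\geq1$, $\delta\in(0,1)$, and a unit vector $\sigma\in\mathbb C^2$, we set
\begin{equation}
\varphi:=\sigma_1\varphi_1+\sigma_2\varphi_2,\qquad b:=\frac M\delta,\qquad
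\ell(w):=e^{ibw}\varphi(w/\delta).
\label{packet}
\end{equation}

\begin{prop}[Positivity on wave packets]\label{prop:packet}
There exist continuous functions $\mathcal E_{M,\delta}(w,k)\geq0$, independent of $\sigma$, such that $f=\W[\ell']$ satisfies
\begin{equation}
\Ima\left(\overline{f_-}f_+\right)\geq\frac{a(k)M}{2\delta}|\varphi(w/\delta)|^2-\mathcal E_{M,\delta}(w,k),
\label{positive}
\end{equation}
and for every $k\leq k_*$
\begin{equation}
\int_\re\mathcal E_{M,\delta}\,dw\leq\frac{C_M}{\rho},
\qquad\quad
\limsup_{\delta\to0^+}\int_\re\mathcal E_{M,\delta}\,dw\leq C_0\,a(k).
\label{errors}
\end{equation}
The constants do not depend on $k$ and $\delta$, and $C_0$ does not depend on $M$.
\end{prop}

\begin{proof}
Let $\mathcal E_{M,\delta}$ be the smallest nonnegative function for which \eqref{positive} holds for all $\sigma$. It vanishes for $w\leq0$. A function that depends linearly on $\sigma$ is bounded by the sum of its moduli for $\sigma=(1,0)$ and $\sigma=(0,1)$. Therefore the norm estimates below remain true when the maximum over $\sigma$ is taken inside the norm.

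Set $E:=\W[\ell]$ and $D:=f-ibE=\W[\delta^{-1}e^{ibw}\varphi'(w/\delta)]$. From \eqref{L2} we obtain, for all $k$,
\begin{equation}
\|E_\pm\|_2^2\leq CM\delta,\qquad\|f_\pm\|_2^2\leq CM^3/\delta,\qquad\|D_\pm\|_2^2\leq Cb.
\label{sizes}
\end{equation}

\step{Uniform bound}

The first term on the right-hand side of \eqref{positive} has integral $aM/2\leq LM/\rho$. It remains to bound $\int|f_+f_-|\,dw$. By \eqref{R1}, \eqref{sizes} and \eqref{soft},
\[
\int_\delta^{+\infty}|f_+f_-|\,dw\leq C_M\,\Theta(k)\leq\frac{C_M}\rho.
\]
On $(0,\delta)$ we distinguish two zones. If $\rho\leq L\delta$, then \eqref{sizes} bounds the integral by $C_M/\delta\leq C_ML/\rho$. If $\rho>L\delta$, then by \eqref{soft} we have $k-\delta/2>k_0$, and the density is at least $\rho/2$ on $[k-\delta/2,k]$. Hence $a\leq2L/\rho$ on this interval. From \eqref{integral} with $\theta=\delta/2$ we deduce that
\[
\|f_-(\cdot,k)\|_{L^2(0,\delta)}\leq\frac{L\delta}\rho\sup_\kappa\|f_+(\cdot,\kappa)\|_2,
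\]
and the integral is again at most $C_M/\rho$.

\step{Limit for fixed $k$ and $M$}

For small $\delta$, formula \eqref{front} applies on $[0,\delta]$. Since $\|\ell'\|_1\leq CM$, it gives $f_+=\ell'+O(1)$ and $f_-=\frac a2\ell+o(1)$ uniformly. We also have $\Ima(\bar\ell\ell')=b|\ell|^2$, because $\varphi_1$ and $\varphi_2$ are real with disjoint supports. Hence $\mathcal E_{M,\delta}=o(1/\delta)$ on $[0,\delta]$, and its integral there tends to $0$.

For $w>\delta$ we write $f_+=-\frac a2E_-+R$ and $f_-=ibE_-+D_-$. Then
\[
\Ima\left(\overline{f_-}f_+\right)\geq\frac a2\left(b|E_-|^2-|D_-||E_-|\right)-|f_-||R|
\geq-\frac{a}{8b}|D_-|^2-|f_-||R|.
\]
By \eqref{sizes}, the integral of the first error is at most $C_0a$. By \eqref{R2} we have $\|R\|_{L^2(\delta,+\infty)}=o(\delta^{1/2})$, so the integral of the second error tends to $0$.
\end{proof}

\section{Proofs of the main results and corollaries}\label{sec:proofs}

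\subsection{Proof of Theorem~\ref{thm:dirac}}

Let $\nu$ satisfy \eqref{tartar} for the pairs $(\eta_n,q_n)$, $n\in\mathbb Z$. If $\nu(\Sigma)=0$, then $\nu$ is the Dirac mass at vacuum. Otherwise, we consider the probability measure $\mu:=\rho\,\nu/\langle\nu,\rho\rangle$ on $\Sigma$. The function $1/\rho$ is $\mu$-integrable, and by \eqref{soft} so are $a$ and $c^{-1/2}$.

\step{Reformulation of Tartar's relation}

For bounded pairs $f=(f_+,f_-)$ and $g=(g_+,g_-)$ we set
\begin{gather*}
\sF(f):=\int c^{-1/2}(f_++f_-)\,d\mu,\qquad
\sH(f):=\int c^{1/2}(f_+-f_-)\,d\mu,\\
B(g,f):=2\int(g_-f_+-g_+f_-)\,d\mu.
\end{gather*}
Let $F_n$, $H_n$ be the functions associated with $(\eta_n,q_n)$. Since $\eta_iq_j-\eta_jq_i=\rho(F_iH_j-F_jH_i)$, relation \eqref{tartar} reads
\[
\langle\mu,F_iH_j-F_jH_i\rangle=\langle\mu,F_i\rangle\langle\nu,q_j\rangle-\langle\mu,F_j\rangle\langle\nu,q_i\rangle.
\]
For $i=0$ we have $F_0=1$ and $H_0=0$, so that $\langle\nu,q_j\rangle=\langle\mu,H_j\rangle+\langle\mu,F_j\rangle\langle\nu,q_0\rangle$. Substituting this back and using \eqref{subst}, we obtain
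\begin{equation}
B(g,f)=\sF(g)\sH(f)-\sF(f)\sH(g)
\label{rank}
\end{equation}
for all pairs in \eqref{expo}. By Proposition~\ref{prop:waves}(i), identity \eqref{rank} holds whenever each of $f$ and $g$ is a wave or the reflection of a wave. All these pairs are bounded and continuous in $\Sigma$.

\step{The Riemann invariants have singular distributions}

Let $\vartheta$ be the density of the absolutely continuous part of the image of $a\mu$ under $w$. We claim that $\vartheta=0$.

For $s\in\re$, let $f=\W[\ell'(\cdot-s)]$ with $\ell$ as in \eqref{packet}. Since $\sF(f)$ is linear in $\sigma\in\mathbb C^2$, we can choose the unit vector $\sigma$ so that $\sF(f)=0$. Then also $\sF(\bar f)=0$, and \eqref{rank} with $g=\bar f$ gives $\int\Ima(\overline{f_-}f_+)\,d\mu=0$. From \eqref{positive} we deduce that
\[
\frac M2\min_{j=1,2}\frac1\delta\int_\re\varphi_j\Big(\frac{w-s}\delta\Big)^2\vartheta(w)\,dw
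\leq\int\mathcal E_{M,\delta}(w-s,k)\,d\mu.
\]
We integrate in $s$ and let $\delta\to0^+$. Both averages on the left converge to $\vartheta(s)$ in $L^1(\re)$. On the right we use \eqref{errors} and the reverse Fatou lemma, with the integrable majorant $C_M/\rho$. The result is
\[
\frac M2\int_\re\vartheta\,ds\leq C_0\int a\,d\mu.
\]
Since $M$ is arbitrary, $\vartheta=0$. Since $a>0$, the image of $\mu$ under $w$ is singular with respect to Lebesgue measure. By reflection, the same is true for $z$.

\step{The two edges}

Let $w_+$ be the supremum of $w$, and $z_-$ the infimum of $z$, on the support of $\mu$. We set $y_+:=w_+-w$ and $y_-:=z-z_-$. We call \emph{edges} the sets $\Gamma_\pm:=\{y_\pm=0\}$, and \emph{corner} their common point $V\in\Sigma$. We normalize the pairs \eqref{expo} as
\[
e_n^+:=e^{-ny_+}(\alpha,\beta)(k,n),\qquad e_n^-:=e^{-ny_-}(\beta,\alpha)(k,n),
\]
and we set $N_n^\pm:=\sF(e_n^\pm)$. For every $\ep>0$, the set $\{y_\pm<\ep\}$ contains a compact set of positive measure, on which $\alpha\to1$ uniformly. Therefore
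\begin{equation}
N_n^\pm\geq c_\ep e^{-\ep n}\qquad\forall n\geq1
\label{subexp}
\end{equation}
for some $c_\ep>0$.

The measures $\mu_n^\pm:=e^{-ny_\pm}\alpha(k,n)\,\mu/N_n^\pm$ satisfy $\int c^{-1/2}d\mu_n^\pm\leq1$. By \eqref{limits} they are bounded and tight in $\Sigma$. From now on $n$ runs along a subsequence for which they converge narrowly to measures $\mu_\pm$. By \eqref{subexp}, $\mu_\pm$ is concentrated on $\Gamma_\pm$.

The ratio $\beta/\alpha$ is bounded and tends to $0$ locally uniformly. Hence
\[
\pm\frac{\sH(e_n^\pm)}{N_n^\pm}\to\Lambda_\pm:=\int c^{1/2}\,d\mu_\pm.
\]
We apply \eqref{rank} to $(f,e_n^+)$ and to $(e_n^-,f)$, divide by $N_n^\pm$, and pass to the limit. We obtain
\begin{equation}
\begin{split}
Y(f)&:=\Lambda_+\sF(f)-\sH(f)=2\int f_-\,d\mu_+,\\
X(f)&:=\Lambda_-\sF(f)+\sH(f)=2\int f_+\,d\mu_-.
\end{split}
\label{XY}
\end{equation}
If $\mu_+$ or $\mu_-$ were zero, then $\sH$ would vanish on all waves, whereas $\sH(e_1^+)>0$. So both measures are nonzero. With $\Lambda:=\Lambda_++\Lambda_->0$, identity \eqref{rank} becomes
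\begin{equation}
\Lambda B(g,f)=Y(g)X(f)-X(g)Y(f).
\label{factor}
\end{equation}

The definitions of $X$, $Y$ and $\Lambda_+$ give the first of the following relations. The second follows from \eqref{XY} and Fatou's lemma:
\begin{equation}
\frac{Y(e_n^+)}{X(e_n^+)}\to0,\qquad\quad\liminf_{n\to+\infty}nY(e_n^+)\geq A_+:=\int a\,d\mu_+>0.
\label{asympt}
\end{equation}
The same relations hold for $e_n^-$, with $X$ and $Y$ exchanged and with $A_-:=\int a\,d\mu_-$.

Finally, \eqref{rank} gives
\[
(\Lambda+o(1))N_n^+N_n^-=B(e_n^-,e_n^+)\leq2\int e^{-n(y_++y_-)}\,d\mu.
\]
In view of \eqref{subexp}, the corner $V$ belongs to the support of $\mu$.

\step{New test functions near the corner}

Let $k_V$ and $a_V$ be the values of $k$ and $a$ at $V$, so that $k=k_V-(y_++y_-)/2$. By Proposition~\ref{prop:waves}(iii), we can choose $C_1$ and then a small $d>0$ such that $K_\pm$ are defined on $[k_V-d,k_V]\times[0,d]$, and there
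\[
K_-\geq a_V/4>C_1d,\qquad|\partial_kK_+|\leq C_1.
\]
Let $S:=\{0\leq y_+<d,\ 0\leq y_-<d\}$. Let $\T_+$ be the space of waves with real datum in $C_c^\infty((w_+-d,+\infty))$, and let $\T_-$ be the analogous space of reflected waves. Elements of $\T_\pm$ vanish where $y_\pm\geq d$. Hence, for $g\in\T_-$ and $f\in\T_+$, the integral that defines $B(g,f)$ extends only over $S$.

We multiply the datum of $e_n^+$ by a fixed cutoff function in $C_c^\infty((w_+-d,+\infty))$ that equals $1$ on $[w_+-d/2,w_+]$. This gives a wave $\tilde e_n^+\in\T_+$. By \eqref{sup}, it differs from $e_n^+$ by $O(n^2e^{-nd/2})$ on the support of $\mu$, so \eqref{asympt} holds also for $\tilde e_n^+$. In particular $X$ and $Y$ are linearly independent on $\T_+$. The same is true on $\T_-$.

Choose $g^1,g^2\in\T_-$ on which $X$ and $Y$ are independent. By \eqref{factor}, for $f\in\T_+$ the numbers $X(f)$ and $Y(f)$ are fixed linear combinations of $B(g^1,f)$ and $B(g^2,f)$. Thus $X$ and $Y$ extend by continuity to the closure $\overline{\T_+}$ of $\T_+$ in $L^2(S,\mu)^2$. They extend separately to $\overline{\T_-}$ in the same way. Identity \eqref{factor} remains true for $g\in\overline{\T_-}$ and $f\in\overline{\T_+}$, with $B$ computed on $S$.

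Now we use singularity. Let $h_1$ and $h_2$ be bounded Borel functions on $(w_+-d,w_+]$. Since the image of $\mu$ under $w$ is singular, there is a sequence of admissible data that converges to $h_1$ in $L^2$ of this image, and to $h_2$ in $L^2$ of Lebesgue measure. Hence $\overline{\T_+}$ contains the pair obtained from \eqref{front}, with $s=w_+-d$, by writing $h_1$ outside the integrals and $h_2$ inside them.

For $\tau\in(0,d)$, we take $h_2$ equal to $1/\tau$ on $[w_+-\tau,w_+]$ and to $0$ elsewhere. We take $h_1$ so that the first component vanishes on $\Gamma_-$. This produces the element $f^\tau\in\overline{\T_+}$ given by
\[
f^\tau_+=\frac1\tau\int_0^{(\tau-y_+)^+}\big[K_+(k,t)-K_+(k+y_-/2,t)\big]dt,
\qquad
f^\tau_-=\frac1\tau\int_0^{(\tau-y_+)^+}K_-(k,t)\,dt.
\]
Note that $k+y_-/2$ depends only on $w$. In $S$ we have
\begin{equation}
|f_+^\tau|\leq C_1y_-\Big(1-\frac{y_+}\tau\Big)^+,\qquad
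\frac{a_V}4\Big(1-\frac{y_+}\tau\Big)^+\leq f_-^\tau\leq C\Big(1-\frac{y_+}\tau\Big)^+,
\label{ftau}
\end{equation}
and $f_-^\tau(V)\to a_V/2$ as $\tau\to0^+$. Let $g^\tau\in\overline{\T_-}$ be given by the reflected construction. It satisfies \eqref{ftau} with the subscripts $+$ and $-$ exchanged.

\step{The edges carry mass}

Since $|g^\tau_-|\leq C_1y_+$ and $n\beta\to a/2$ uniformly in $S$, dominated convergence gives
\[
nB(g^\tau,\tilde e_n^+)\to-I_+(\tau),\qquad I_+(\tau):=\int_{\Gamma_+\cap S}a\,g^\tau_+\,d\mu.
\]
We compare this limit with \eqref{factor} and \eqref{asympt}. If $Y(g^\tau)\neq0$, then $nB(g^\tau,\tilde e_n^+)$ would be unbounded. Hence $Y(g^\tau)=0$, and then $A_+|X(g^\tau)|\leq\Lambda I_+(\tau)$. In the same way,
\[
X(f^\tau)=0,\qquad A_-|Y(f^\tau)|\leq\Lambda I_-(\tau),\qquad
I_-(\tau):=\int_{\Gamma_-\cap S}a\,f^\tau_-\,d\mu.
\]
Applying \eqref{factor} to $(g^\tau,f^\tau)$, we conclude that
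\begin{equation}
A_+A_-\,|B(g^\tau,f^\tau)|\leq\Lambda\,I_+(\tau)\,I_-(\tau).
\label{key}
\end{equation}

By \eqref{ftau} and the choice of $d$, the integrand of $B(g^\tau,f^\tau)$ is nonpositive in $S$, and negative near $V$. Since $V$ is in the support of $\mu$, the left-hand side of \eqref{key} is positive. Therefore $\mu(\Gamma_+)>0$ and $\mu(\Gamma_-)>0$.

\step{Conclusion}

By dominated convergence we now have
\[
N_n^\pm\to N_\pm:=\int_{\Gamma_\pm}c^{-1/2}\,d\mu>0,\qquad\mu_\pm=\frac{\mu|_{\Gamma_\pm}}{N_\pm},
\qquad\Lambda N_+N_-=\lim_{n\to+\infty}B(e_n^-,e_n^+)=2\mu_V,
\]
where $\mu_V:=\mu(\{V\})$. In particular $\mu_V>0$. As $\tau\to0^+$, each of $|B(g^\tau,f^\tau)|$, $I_+(\tau)$ and $I_-(\tau)$ tends to $a_V^2\mu_V/2$. Hence \eqref{key} gives
\[
\int_{\Gamma_+}a\,d\mu\cdot\int_{\Gamma_-}a\,d\mu\leq(a_V\mu_V)^2.
\]
The corner alone contributes $a_V\mu_V$ to each factor. Since $a>0$, the edges carry no other mass, and $\mu_\pm=(\mu_V/N_\pm)\delta_V$.

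Now \eqref{XY} and \eqref{factor} give $B(g,f)=2\mu_V(g_-f_+-g_+f_-)(V)$. We choose $g=e_1^-$ and $f=e_1^+$, for which
\[
g_-f_+-g_+f_-=e^{-y_+-y_-}(\alpha^2-\beta^2)>0\qquad\text{in }\Sigma.
\]
It follows that $\mu=\delta_V$. Therefore $\nu=\theta\delta_V+(1-\theta)\delta_{(0,0)}$ for some $\theta\in(0,1]$. Relation \eqref{tartar} for the indices $-1$ and $1$ gives $\theta=\theta^2$, and hence $\nu=\delta_V$.
\qed

\subsection{Proof of Theorem~\ref{thm:exist}}

We use three classical results (see~\cite{CCS,Murat,Tartar} and the book~\cite{Dafermos}).
\begin{itemize}
\item \emph{Invariant regions.} Let $K\subseteq\re^2$ be a compact convex set bounded by finitely many $C^2$ arcs. Let $\mathcal G$ be a flux of class $C^2$ near $K$, and assume that the normals to the arcs are left eigenvectors of $\nabla\mathcal G$. Then $U_t+\mathcal G(U)_x=\ep U_{xx}$ has a global classical solution with values in $K$, for every smooth datum with values in $K$ that is constant outside a compact set.
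\item \emph{Murat's lemma.} A sequence that is bounded in $W^{-1,\infty}_{\mathrm{loc}}$, and is the sum of a sequence precompact in $H^{-1}_{\mathrm{loc}}$ and a locally bounded sequence of measures, is precompact in $H^{-1}_{\mathrm{loc}}$.
\item \emph{The div-curl lemma.} Let $U^j$ take values in a compact set, and assume that $\eta(U^j)_t+q(U^j)_x$ is precompact in $H^{-1}_{\mathrm{loc}}$ for countably many continuous pairs. Then, along a subsequence, the Young measures of $U^j$ satisfy \eqref{tartar} for these pairs at almost every point.
\end{itemize}

\step{Compactness}

For entropy solutions $U^j$, the distributions $\eta_n(U^j)_t+q_n(U^j)_x$ are nonpositive and bounded in $W^{-1,\infty}$. Hence they are locally bounded measures, and they are precompact in $H^{-1}_{\mathrm{loc}}$. By Theorem~\ref{thm:dirac}, the Young measures of a subsequence are Dirac masses. This is equivalent to convergence in $L^1_{\mathrm{loc}}$, and proves (ii).

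\step{Approximate solutions}

Following~\cite{Lu}, for $\delta\in(0,\rho_*)$ we set
\[
\Fl_\delta(U):=\Fl(U)-\delta\left(u,\ \frac{u^2}2+\int_{\rho_*}^\rho\frac{p'(r)}r\,dr\right).
\]
A direct computation gives
\begin{equation}
\nabla\Fl_\delta=\nabla\Fl-\frac\delta\rho\left(\nabla\Fl-uI\right).
\label{jacobian}
\end{equation}
Thus $\nabla w$ and $\nabla z$ are left eigenvectors of $\nabla\Fl_\delta$, and $\nabla\Fl_\delta=uI$ where $\rho=\delta$. Therefore $\Sigma_\delta:=\Sigma\cap\{\rho\geq\delta\}$ is an invariant region.

Let $U_*:=(\rho_*,\rho_*u_*)$. We replace $U_0$ by $U_*$ for $|x|>1/\delta$, mollify at scale $\delta$, and take the convex combination with $U_*$ that gives weight $\delta/\rho_*$ to $U_*$. The resulting data take values in $\Sigma_\delta$ and converge to $U_0$ in $L^1_{\mathrm{loc}}$. Let $U^\delta$ be the corresponding solution of
\[
U_t+\Fl_\delta(U)_x=\ep U_{xx}.
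\]
By Proposition~\ref{prop:expo} and the compactness of $\Sigma_\delta$, we can choose $\ep=\ep(\delta)\in(0,\delta)$ so small that
\begin{equation}
\ep\,|\nabla\eta_n\cdot Z|^2\leq\delta\,\nabla^2\eta_n(Z,Z)\quad\text{in }\Sigma_\delta,
\qquad\text{for all }Z\in\re^2\text{ and }1\leq|n|\leq1/\delta.
\label{epsilon}
\end{equation}

\step{Entropy balance}

Let $(\eta,q)$ be a convex weak pair. By \eqref{FH}, the form $F\,du+H\rho^{-2}d\rho$ is closed. Let $\Psi$ be its primitive that vanishes at $U_*$, and let $Q:=\Psi+H/\rho$. Then $\rho\,dQ=dq-u\,d\eta$, so by \eqref{jacobian} the function $q-\delta Q$ is a flux for $\eta$ with respect to $\Fl_\delta$. Hence, along $U^\delta$,
\begin{equation}
\eta_t+q_x=\delta Q_x+\ep\eta_{xx}-\ep\nabla^2\eta(U_x,U_x).
\label{balance}
\end{equation}

We compute $\Psi$ by integrating first along $u=u_*$, and then at constant density. By \eqref{weak},
\[
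|Q|\leq\frac{\omega(\rho)}\rho+\int_\rho^{\rho_*}\frac{\omega(r)}{r^2}\,dr
\]
for some bounded function $\omega$ with $\omega(0^+)=0$. Thus $\rho Q\to0$ uniformly as $\rho\to0^+$, and therefore $\sup_{\Sigma_\delta}\delta|Q|\to0$ as $\delta\to0^+$.

\step{Passage to the limit}

Testing \eqref{balance} against cutoff functions shows that $\ep\nabla^2\eta(U_x,U_x)$ is bounded in $L^1_{\mathrm{loc}}$. For $\eta=\eta_n$ with $n\neq0$, condition \eqref{epsilon} then gives $\ep\eta_x\to0$ in $L^2_{\mathrm{loc}}$. The same holds for $\eta_0=\rho$ if we also require $\ep|Z|^2\leq\delta\,\nabla^2\eta_1(Z,Z)$ in $\Sigma_\delta$.

By Murat's lemma, $\eta_n(U^\delta)_t+q_n(U^\delta)_x$ is precompact in $H^{-1}_{\mathrm{loc}}$ for every $n$, along any sequence $\delta\to0^+$. The div-curl lemma and Theorem~\ref{thm:dirac} provide a subsequence that converges almost everywhere to some $U$ with values in $\overline\Sigma$. For any convex weak pair, we test \eqref{balance} against $\phi\geq0$, drop the last term, and pass to the limit. This gives \eqref{entropy} and proves (i).
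\qed

\subsection{Proof of Corollary~\ref{cor:point}}

The second condition in \eqref{point} gives $a+\rho\,|da/d\rho|\leq C(p')^{-1/2}$. Since $dk=\sqrt{p'}\,d\rho/\rho$, the integral in \eqref{H2} is at most
\[
C\int_\rho^{\rho_*}\frac{dr}{r\sqrt{p'(r)}}.
\]
By the first condition in \eqref{point}, this is at most $C/\rho$, with a new constant.
\qed

\end{document}
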